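\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Secondary terms for pairs of quadratic forms]{Secondary and higher order terms for the number of zeros of a pair of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(X)$ be a smoothed count of the integral zeros of size $X$ of a nonsingular pair of quadratic forms in $n$ variables. For one form the error in the Hardy--Littlewood formula is $O(X^{n/2+\varepsilon})$. We show that this square root cancellation fails for two forms. For $n\geq 41$ we prove that
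$$
N(X)=c_0X^{n-4}+c_1X^{\frac23(n-4)}+O(X^{\frac23(n-4)-\delta})
$$
for some $\delta>0$. The constant $c_1$ is a product of local integrals, and it can have either sign. More generally, we give an explicit formula for $N(X)$ with error $O(X^{n/2+4})$. If $n$ is large in terms of $m$, its $m$th term is $(c_m+o(1))B^{(m+1)/(2m+1)}$, where $B=X^{n-4}$. The new terms come from approximating the variable of the circle method by rational functions instead of rational numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The circle method for a pair of quadratic forms}
Let
$$
Q(x)=\tfrac12x^tJx,\qquad Q'(x)=\tfrac12x^tJ'x
$$
be integral quadratic forms in $n$ variables. We assume throughout that the pair is nonsingular, meaning that $\det(\alpha_0J+\alpha_1J')$ is a product of $n$ pairwise nonproportional linear forms. Equivalently, $Q=Q'=0$ defines a smooth variety $Y\subset\mathbb{P}^{n-1}$ of codimension two. For a Schwartz function $f\in\mathcal{S}(\RR^n)$ and $X\geq1$ put
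$$
N(X):=\sum_{\substack{x\in\ZZ^n\\ Q(x)=Q'(x)=0}}f\left(\frac{x}{X}\right).
$$
When $n$ is large the circle method gives
\begin{equation}\label{HL}
N(X)=c_0X^{n-4}+O(X^{n-4-\delta})
\end{equation}
for some $\delta>0$, where $c_0$ is the product of the singular series and the singular integral. This paper is about what lies beneath the main term.

For a single form the answer is known. Heath-Brown \cite{HB1} bounded the error by $X^{n/2+\varepsilon}$, essentially the square root of the number of points in the box. For even $n$, Getz \cite{Getz1} isolated a secondary term of size $X^{n/2}$. In \cite[\S1.3]{Getz1} he raised the problem of finding secondary and higher order terms for systems of forms and for forms of higher degree.

We solve this problem for pairs of quadratic forms in many variables. One might expect the error in \eqref{HL} to be about $X^{n/2}$ again, since this is the typical size of the underlying exponential sum. It is in general much larger.

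\subsection{Statement of results}

\begin{thm}\label{thm:main}
Let $n\geq41$ and $\varepsilon>0$. Then
$$
N(X)=c_0X^{n-4}+c_1X^{(2n-8)/3}+O\left(X^{(2n-10)/3+\varepsilon}+X^{3n/5}\right),
$$
where $c_1$ is the absolutely convergent product of local integrals \eqref{cm}.
\end{thm}

These are the first two terms of a longer formula. After changing the basis of the pencil by an element of $\SL_2(\ZZ)$ we may assume that $\det J\neq0$. The matrix $M:=J^{-1}J'$ has distinct eigenvalues $\lambda_1,\dots,\lambda_n$. To a rational function $\kappa(t)$ with no pole at any $\lambda_j$ we attach a symmetric matrix and a quadratic form:
$$
J_\kappa:=J\kappa(M),\qquad Q_\kappa(x):=\tfrac12x^tJ_\kappa x.
$$
Thus $Q_1=Q$ and $Q_t=Q'$. Let $P_j$ be the space of polynomials of degree at most $j$. The \emph{order} of $\kappa$ is the least $m$ such that $\kappa=a/b$ with $a\in P_{m+1}$ and $b\in P_m$. For a field $k\supseteq\QQ$ let $K_m(k)$ be the set of $\kappa\in k(t)$ of order $m$ with no pole at any $\lambda_j$. Then $K_0=P_1$ is the pencil itself, and each $K_m$ is stable under translation by $P_1$.

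Let $\psi_\infty(x)=e(-x)$, where $e(x)=e^{2\pi ix}$, and let $\psi_p$ be the standard character of $\QQ_p$, so that $\prod_v\psi_v$ is trivial on $\QQ$. Let $f_\infty=f$ and let $f_p$ be the characteristic function of $\ZZ_p^n$. Put
\begin{equation}\label{IPhi}
I_v(\kappa):=\int_{\QQ_v^n}f_v(x)\psi_v(Q_\kappa(x))\,dx,\qquad
\Phi_v(\kappa):=\int_{P_1(\QQ_v)}I_v(\kappa+\beta)\,d\beta.
\end{equation}
So $\Phi_v(\kappa)$ is the local density of solutions of $Q=Q'=0$, twisted by $\psi_v(Q_\kappa)$. We define
\begin{equation}\label{Tm}
T_m(X):=X^{n-4}\sum_{\kappa\in K_m(\QQ)/P_1(\QQ)}\Phi_\infty(X^2\kappa)\prod_p\Phi_p(\kappa).
\end{equation}
For $m=0$ the sum has one term, and $T_0(X)=c_0X^{n-4}$.

\begin{thm}\label{thm:explicit}
Let $m\geq0$ and $n\geq10m+14$. For $j\leq m$ the sum defining $T_j(X)$ converges absolutely, and $T_j(X)\ll X^{n(j+1)/(2j+1)}$. Moreover
$$
N(X)=\sum_{j=0}^mT_j(X)+O\left(X^{\frac n2+1+\frac{n-2}{4m+6}}\right).
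$$
In particular, if $n\geq38$ and $m=\lfloor(n-14)/10\rfloor$ then the error is $O(X^{n/2+4})$.
\end{thm}

The next theorem gives the size of the individual terms. In terms of the anticanonical height $B=X^{n-4}$ they are $B,\ B^{2/3},\ B^{3/5},\ B^{4/7}$, and so on.

\begin{thm}\label{thm:higher}
Let $m\geq1$ and $n\geq17m^2+24$. As $X\to\infty$ one has
$$
N(X)-\sum_{j=0}^{m-1}T_j(X)=(c_m+o(1))X^{\frac{m+1}{2m+1}(n-4)},
$$
where $c_m$ is the absolutely convergent product \eqref{cm}.
\end{thm}

Like $c_0$, the constants $c_m$ can vanish for local reasons. We give a sufficient condition for nonvanishing.

\begin{thm}\label{thm:nonzero}
Let $m\geq1$ and $n\geq17m^2+24$. Assume that the forms $Q_{t^i}$, $0\leq i\leq2m+1$, have a nontrivial common real zero. This holds, for example, if at least $2m+2$ of the $\lambda_j$ are not real. Then there is a nonsingular integral matrix $A$ such that, for the pair $Q(Ax),Q'(Ax)$, the constant $c_m$ takes both positive and negative values as $f$ runs over the nonnegative functions in $C_c^\infty(\RR^n-0)$.
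\end{thm}

The substitution $x\mapsto Ax$ changes the integral model but not the variety $Y$. Since $c_1$ can be negative for $f\geq0$, the secondary term is not the count of points on an accumulating subset.

By a smooth metric we mean a smooth, even, positive function $\|\cdot\|$ on $\RR^n-0$ that is homogeneous of degree one. Representing points by primitive integral vectors, form the height zeta function $Z(z):=\sum_{x\in Y(\QQ)}\|x\|^{-(n-4)z}$.

\begin{cor}\label{cor:zeta}
Let $n\geq41$. For some $\delta>0$ the function $Z(z)$ continues to $\mathrm{Re}(z)>\frac23-\delta$, and it is holomorphic there apart from at most simple poles at $1$ and $\frac23$. For the pair given by Theorem \ref{thm:nonzero} with $m=1$, the pole at $\frac23$ is present for some smooth metric.
\end{cor}

The bounds on $n$ are unlikely to be optimal. The exponent $(2n-8)/3$ exceeds $n/2$ as soon as $n\geq17$, but we do not prove that the secondary term can be detected when $17\leq n\leq40$. We also do not treat systems of three or more forms.

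\subsection{Related literature}
Birch \cite{Birch} proved \eqref{HL} for $n\geq14$. For suitable weights the range was extended to $n\geq11$ by Munshi \cite{Munshi}, to $n\geq10$ by Li, Rydin Myerson and Vishe \cite{LRV}, and to $n\geq9$ by Kim and Yeon \cite{KY}; see also \cite{HBP}. These papers aim to reduce the number of variables, and they bound the error in \eqref{HL} from above.

The closest earlier results concern one quadratic form. Besides \cite{HB1,Getz1}, Tran \cite{Tran} found the secondary term for odd $n$, and Getz \cite{Getz2} proved a complete summation formula for even $n$. A quadric is a homogeneous space, whereas $Y$ has a finite automorphism group. Lower order terms in the circle method are also known to arise from a sharp cutoff \cite{VW} and, conditionally, from linear subvarieties \cite{HB2}. Neither source is responsible for the terms found here. There is a formal resemblance to moments of quadratic $L$-functions, for which Diaconu and Twiss \cite{DT} conjecture an infinite sequence of lower order terms.

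Two ingredients of the proof are classical. One is that a theta sum is governed by rational approximations to its matrix; see \cite{MW} for a modern treatment. The other is the relation between Pad\'e approximation and Hankel matrices, which goes back to Jacobi and Kronecker. We prove the versions that we need. The results we quote are Weil's theorems on quadratic characters \cite{Weil}, Ekedahl's sieve \cite{Ekedahl}, and Martin's theorem on $p$-adic solubility \cite{Martin}.

\subsection{Idea of the proof}
One has $N(X)=\int_{[0,1]^2}S(\alpha)\,d\alpha$, where
$$
S(\alpha):=\sum_{x\in\ZZ^n}f\left(\frac xX\right)e(Q_\alpha(x)),\qquad \alpha=\alpha_0+\alpha_1t\in P_1(\RR).
$$
Suppose for illustration that $Q=\sum x_j^2$ and $Q'=\sum\lambda_jx_j^2$. Take an integer $g\asymp X^{2/3}$ and let $(\alpha_0,\alpha_1)=(1/g,1/g^2)$. The denominator $g^2$ is much larger than $X$, so this point lies on the minor arcs. However,
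$$
\frac1g+\frac{\lambda_j}{g^2}=\frac1{g-\lambda_j}+O(X^{-2})
$$
for every $j$. Each variable therefore sees a denominator of size $g$, and $S(\alpha)$ can be as large as $X^ng^{-n/2}\asymp X^{2n/3}$. The reason is that the polynomial $\alpha$ is close to the rational function $1/(g-t)$.

We accordingly attach a major arc to every rational function of order at most $m$. A version of Dirichlet's theorem shows that these arcs account for $S(\alpha)$ at every $\alpha$, with an error that improves as $m$ grows. Integrating gives Theorem \ref{thm:explicit}. All degenerate Gauss sums are controlled by one inequality for the resultant of the numerator and denominator.

The main contribution to $T_m$ comes from the fractions $a/b$ with bounded resultant. To count them we use Hankel matrices, which parametrize them by lattice points $\xi\in\ZZ^{2m}$. The product formula for the Weil index shows that the arguments of the corresponding Gauss sums do not oscillate like a Jacobi symbol. After a normalization the Gauss sums are almost periodic in $\xi$, so the sum over $\xi$ is a Riemann sum.

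\subsection{Outline}
In \S\ref{sec:notation} we fix notation and set up coordinates on $K_m$. The global arguments come next. Theorem \ref{thm:explicit} is proved in \S\ref{sec:explicit} and the other results in \S\ref{sec:asymptotic}. These two sections quote the local results of \S\S\ref{sec:bounds}--\ref{sec:unram}, which do not depend on them.

\section{Notation}\label{sec:notation}

\subsection{Polynomials}
For $(a,b)\in P_{m+1}\times P_m$ let $\Res(a,b)$ be the determinant of the Sylvester map
$$
P_{m-1}\times P_m\longrightarrow P_{2m},\qquad(h,h')\longmapsto ha+h'b.
$$
It has degree $m$ in $a$ and degree $m+1$ in $b$, and it is unchanged by $a\mapsto a+\beta b$ for $\beta\in P_1$. The set $K_m(k)$ consists of the quotients $a/b$ with $\Res(a,b)\det b(M)\neq0$, and $\kappa\in K_m(k)$ determines $(a,b)$ up to a scalar.

In suitable coordinates over $\overline{\QQ}$ one has
\begin{equation}\label{diag}
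Q_\kappa(x)=\sum_{j=1}^n\kappa(\lambda_j)x_j^2.
\end{equation}
A change of basis of the pencil by $\SL_2$ acts on $P_j$ as on binary forms of degree $j$. It acts on rational functions as on homogeneous functions of degree one in two variables. The map $\kappa\mapsto Q_\kappa$, the resultant, and the constructions of \S\ref{ssec:hankel} are all compatible with this action.

\subsection{Local notation}
We extend each absolute value $|\cdot|_v$ to an algebraic closure of $\QQ_v$ containing $\overline{\QQ}$. For a vector, matrix or polynomial, $|\cdot|_v$ is the maximum over its entries. Additive Haar measures are self-dual with respect to $\psi_v$, and $d^\times r$ gives $\ZZ_p^\times$ measure one. We put
$$
I_v(\kappa,y):=\int_{\QQ_v^n}f_v(x)\psi_v(Q_\kappa(x)+x^ty)\,dx,\qquad
H_v(\kappa):=\prod_{j=1}^n\max(1,|\kappa(\lambda_j)|_v).
$$
Implied constants may depend on $Q,Q',f,m$ and $\varepsilon$. The symbol $\ll_v$ indicates implied constants $C_v\geq1$ with $\prod_vC_v<\infty$. Such estimates can be multiplied over all places.

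Let $G(y)=\frac12y^tCy$ be a nondegenerate quadratic form over $\QQ_v$, and let $G^\vee(z)=\frac12z^tC^{-1}z$. By \cite[\S14]{Weil} there is a number $\gamma_v(G)$ of modulus one such that
\begin{equation}\label{weil}
\int h(y)\psi_v(G(y))\,dy=\gamma_v(G)|\det C|_v^{-1/2}\int\widehat h(z)\psi_v(-G^\vee(z))\,dz
\end{equation}
for all Schwartz functions $h$. It depends only on the isometry class of $G$, so it is locally constant in $G$, and $\gamma_v(-G)=\overline{\gamma_v(G)}$. If $G$ is defined over $\QQ$ then $\prod_v\gamma_v(G)=1$ by \cite[\S30]{Weil}.

\subsection{Coordinates on $K_m$}\label{ssec:hankel}
Let $m\geq1$. We regard $\xi=(\xi_0,\dots,\xi_{2m-1})\in k^{2m}$ as the linear form on $P_{2m-1}$ with $\xi(t^i)=\xi_i$. Put
$$
B_\xi(t):=(t\xi_{i+j}-\xi_{i+j+1})_{0\leq i,j<m},\qquad b_\xi:=\det B_\xi\in P_m.
$$
The coefficient of $t^m$ in $b_\xi$ is $\Delta(\xi):=\det(\xi_{i+j})$.

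If $\Res(a,b)\neq0$, define a linear form on $P_{2m-1}$ by
\begin{equation}\label{resdef}
\res(a,b)(h):=\pm\frac{\det(a,ta,\dots,t^{m-2}a,\ b,tb,\dots,t^{m-1}b,\ h)}{\Res(a,b)}.
\end{equation}
It is homogeneous of degree $-1$ in each of $a$ and $b$. Suppose that the coefficient $b_m$ of $t^m$ in $b$ is nonzero. Write $E=k[t]/(b)=k[\theta]$, and let $\tau:E\to k$ be $b_m^{-1}$ times the coefficient of $\theta^{m-1}$. The pairing $\tau(xy)$ has Gram determinant $\pm b_m^{-m}$. Reducing columns modulo $b$ gives
\begin{equation}\label{restau}
\Res(a,b)=\pm b_m^{m+1}\mathrm{N}_{E/k}(a(\theta)),\qquad\res(a,b)(h)=\tau\left(\frac{h(\theta)}{a(\theta)}\right).
\end{equation}
The second identity fixes the sign in \eqref{resdef}, which depends only on $m$.

\begin{lem}\label{lem:hankel}
If $b_\xi\neq0$ then there is an $a_\xi\in P_{m+1}(k)$, unique modulo $b_\xi P_1(k)$, with $\res(a_\xi,b_\xi)=\xi$. One has $\Res(a_\xi,b_\xi)=\pm1$. The class $\kappa_\xi$ of $a_\xi/b_\xi$ modulo $P_1$ has the following properties.
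\begin{enumerate}
\item One has $\kappa_{u\xi}=u^{-2m-1}\kappa_\xi$ for $u\in k^\times$.
\item Every element of $K_m(k)/P_1(k)$ equals $r\kappa_\xi$ for some $r\in k^\times$ and some $\xi$. The pair $(r,\xi)$ is unique up to $(r,\xi)\mapsto(u^{2m+1}r,u\xi)$.
\item If $\Delta(\xi)\neq0$ and $a_\xi$ is chosen of degree less than $m$, then $a_\xi/b_\xi$ is $\Delta(\xi)^{-2}$ times the last diagonal entry of $B_\xi(t)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Using the action of $\SL_2(k)$ we may assume that the denominator under discussion has degree exactly $m$. If $\xi=\res(a,b)$ then $B_\xi(t)$ is the Gram matrix of the pairing
\begin{equation}\label{gram}
(x,y)\longmapsto\tau\big((t-\theta)xy/a(\theta)\big)
\end{equation}
on $E$. By \eqref{restau} its determinant is
\begin{equation}\label{bres}
b_\xi=\pm b/\Res(a,b).
\end{equation}

Conversely, let $\Delta(\xi)\neq0$. There is a unique monic $b$ of degree $m$ with $\xi(bP_{m-1})=0$. Then $\xi$ descends to $E$, and the pairing $\xi(xy)$ is nondegenerate. Hence $\xi=\tau(\,\cdot\,/a(\theta))$ for a unique unit $a(\theta)$ of $E$. By \eqref{bres}, $b_\xi$ is proportional to $b$. Rescaling $(a,b)$ gives the existence and uniqueness of $a_\xi$, and \eqref{bres} then gives $\Res(a_\xi,b_\xi)=\pm1$.

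Since $b_{u\xi}=u^mb_\xi$ we have $a_{u\xi}=u^{-m-1}a_\xi$, which proves (1). Given $a/b\in K_m(k)$, put $\xi=\res(a,b)$. Then $b_\xi=ub$ and $a_\xi=a/u$ for some $u\in k^\times$, so $a/b=u^2\kappa_\xi$. Since $\res(ra_\xi,b_\xi)=\xi/r$, the class $r\kappa_\xi$ determines the line through $\xi$. This proves (2).

Finally take $(a,b)=(a_\xi,b_\xi)$. Under \eqref{gram} the linear form $\tau$ is represented by $a(\theta)/(t-\theta)$, and the last coordinate on $E$ is $\Delta(\xi)\tau$. So the last diagonal entry of $B_\xi^{-1}$ is $\Delta(\xi)^2\tau(a(\theta)/(t-\theta))$. When $\deg a<m$, partial fractions give $\tau(a(\theta)/(t-\theta))=a(t)/b(t)$.
\end{proof}

\subsection{The local constants}
Let $G_\xi$ be the quadratic form in $mn$ variables with block matrix $(\xi_{i+j}J'-\xi_{i+j+1}J)_{0\leq i,j<m}$. Its determinant is
$$
D(\xi):=(\det J)^m\det b_\xi(M).
$$
For $r\in\QQ_v^\times$ and $\xi\in\QQ_v^{2m}$ with $D(\xi)\neq0$ put
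$$
\Psi_v(r,\xi):=\gamma_v(-G_\xi/r)\,|D(\xi)|_v^{-1/2}\,\Phi_v(r\kappa_\xi).
$$
By Lemma \ref{lem:hankel}(1),
\begin{equation}\label{homog}
\Psi_v(u^{2m+1}r,u\xi)=|u|_v^{-mn/2}\Psi_v(r,\xi).
\end{equation}
We write
$$
s:=\frac{m(n-4)}{4m+2},\qquad W(\xi):=\Psi_\infty(1,\xi).
$$
The constants in the introduction are $c_m:=\prod_vc_{m,v}$, where
\begin{equation}\label{cm}
c_{m,\infty}:=\int_{\RR^{2m}}W(\xi)\,d\xi,\qquad
c_{m,p}:=\int_{\QQ_p^\times}\int_{|\xi|_p=1}|r|_p^s\Psi_p(r,\xi)\,d\xi\,d^\times r.
\end{equation}
If $f_v$ is real then $\Psi_v(-r,\xi)=\Psi_v(r,-\xi)=\overline{\Psi_v(r,\xi)}$, so $c_{m,v}$ is real.

\section{The explicit formula}\label{sec:explicit}

Fix $\alpha\in P_1(\RR)$. All estimates in this section are uniform in $\alpha$. Define a norm on pairs of real polynomials by
$$
\|(a,b)\|_\alpha:=\max\left(X|a-\alpha b|,\ |b|/X\right).
$$
Write $\kappa\in K_m(\QQ)$ as $a/b$ with $a,b$ coprime in $\ZZ[t]$, and put $\nu(\kappa):=\|(a,b)\|_\alpha$. The approximation to $S(\alpha)$ attached to $\kappa$ is
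$$
S_\kappa(\alpha):=X^nI_\infty(X^2(\kappa-\alpha))\prod_pI_p(\kappa).
$$

\begin{lem}\label{lem:poisson}
Let $n\geq2m+2$ and $\kappa\in K_m(\QQ)$. Then
$$
S_\kappa(\alpha)\ll X^{\frac{n+1}2}\nu(\kappa)^{-\frac{n-2m-1}2},\qquad
S(\alpha)-S_\kappa(\alpha)\ll X^{\frac{n+1}2}\nu(\kappa)^{\frac{n+2m+1}2}.
$$
\end{lem}

\begin{proof}
Write $\nu=\nu(\kappa)$. We apply Lemma \ref{lem:resultant} to $(a,b)$ at each prime and to $(X^2(a-\alpha b),b)$ at the real place. This gives
$$
H_p(\kappa)\gg_p\frac{|\Res(a,b)|_p}{|\det b(M)|_p},\qquad
H_\infty(X^2(\kappa-\alpha))\gg\frac{X^{2m}|\Res(a,b)|(X\nu)^{n-2m-1}}{|\det b(M)|}.
$$
Let $H$ be the product of these quantities over all places. By the product formula,
\begin{equation}\label{globalH}
X^nH^{-1/2}\ll X^{(n+1)/2}\nu^{-(n-2m-1)/2}.
\end{equation}
Together with Lemma \ref{lem:gauss}, this proves the first estimate.

Fix an integer $N_0\geq1$ such that $N_0M^i$ has even integral entries for $0\leq i\leq m+1$. The lattice $L=N_0b(M)\ZZ^n$ satisfies $L\subset\ZZ^n$ and $J_\kappa L\subset2\ZZ^n$. Hence $e(Q_\kappa(x))$ is an $L$-periodic function on $\ZZ^n$, and Poisson summation gives
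$$
S(\alpha)=X^n\sum_{y\in L^*}I_\infty(X^2(\kappa-\alpha),Xy)\prod_pI_p(\kappa,y),
$$
where $L^*$ is the dual lattice. The term $y=0$ is $S_\kappa(\alpha)$.

Put $C=X^2J_{\kappa-\alpha}$. Since $Cb(M)=X^2J(a-\alpha b)(M)$, the matrix $(1+C^2)^{1/2}b(M)$ has norm $O(X\nu)$. The map $y\mapsto z=N_0b(M)^ty$ identifies $L^*$ with $\ZZ^n$, and we obtain
$$
|(1+C^2)^{-1/2}Xy|\gg|z|/\nu.
$$
By Lemma \ref{lem:gauss},
$$
S(\alpha)-S_\kappa(\alpha)\ll X^nH^{-1/2}\sum_{0\neq z\in\ZZ^n}(1+|z|/\nu)^{-n-1}\ll X^nH^{-1/2}\nu^n.
$$
The second estimate now follows from \eqref{globalH}.
\end{proof}

\begin{lem}\label{lem:dirichlet}
Let $X$ be sufficiently large, and let $K=\bigcup_{j\leq m}K_j(\QQ)$.
\begin{enumerate}
\item There is a $\kappa_0\in K$ with $\nu(\kappa_0)\ll X^{1/(2m+3)}$.
\item Distinct $\kappa,\kappa'\in K$ satisfy $\nu(\kappa)\nu(\kappa')\gg1$.
\item For $U\geq1$ there are $O(U^{4m+6})$ elements $\kappa\in K$ with $\nu(\kappa)\leq U$.
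\item If $\kappa\in K_j(\QQ)$ then $\nu(\kappa)\gg X^{-1/(2j+1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
The ball $\|(a,b)\|_\alpha\leq U$ in $P_{m+1}(\RR)\times P_m(\RR)$ has volume $(2U)^{2m+3}/X$. For $U=X^{1/(2m+3)}$ it contains a nonzero integral point, by Minkowski's theorem. Polynomials of bounded degree satisfy $|hh'|\asymp|h||h'|$. We may therefore divide out the greatest common divisor, and we obtain coprime $a,b\in\ZZ[t]$ with $\|(a,b)\|_\alpha\ll X^{1/(2m+3)}$.

Suppose that $b(\lambda_j)=0$. Then $a(\lambda_j)$ is a nonzero algebraic number of bounded degree and denominator. Each of its conjugates has the form $(a-\alpha b)(\lambda_i)$, which is $O(X^{-2/3})$. This is impossible for large $X$. So $a/b\in K$, proving (1).

Let $w=(a,b)$ and $w'=(a',b')$ represent distinct elements of $K$. Then
$$
1\leq|ab'-a'b|=|(a-\alpha b)b'-(a'-\alpha b')b|\ll\|w\|_\alpha\|w'\|_\alpha,
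$$
which is (2). The polynomial $ab'-a'b$ is unchanged when $w$ is replaced by $w-w'$, so also $\|w-w'\|_\alpha\|w'\|_\alpha\gg1$. The points counted in (3) therefore lie in a ball of radius $U$ in dimension $2m+3$ and are at distance $\gg1/U$ from each other. This proves (3). For (4), note that
\[
1\leq|\Res(a,b)|=|\Res(a-\alpha b,b)|\ll(\nu/X)^j(X\nu)^{j+1}=X\nu^{2j+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
The hypothesis on $n$ says that $(n-2m-1)/2>4m+6$. By Lemmas \ref{lem:poisson} and \ref{lem:dirichlet}(3), the sum of $|S_\kappa(\alpha)|$ over the $\kappa\in K$ with $\nu(\kappa)\geq1$ is $O(X^{(n+1)/2})$. There are only $O(1)$ other elements of $K$. Bounding these by means of Lemma \ref{lem:dirichlet}(4), we find that
\begin{equation}\label{absbound}
\sum_{\kappa\in K_j(\QQ)}|S_\kappa(\alpha)|\ll X^{\frac{n+1}2+\frac{n-2j-1}{4j+2}}=X^{\frac{n(j+1)}{2j+1}}\qquad(j\leq m).
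\end{equation}
This holds for all $X\geq1$, since only part (1) of Lemma \ref{lem:dirichlet} needs $X$ to be large.

Now let $X$ be large and take $\kappa_0$ as in part (1). By part (2), every other $\kappa\in K$ has $\nu(\kappa)\gg X^{-1/(2m+3)}$. We apply the second estimate of Lemma \ref{lem:poisson} to $\kappa_0$ and the first to the other $\kappa$. This gives
\begin{equation}\label{pointwise}
S(\alpha)=\sum_{\kappa\in K}S_\kappa(\alpha)+O\left(X^{\frac{n+1}2+\frac{n+2m+1}{4m+6}}\right).
\end{equation}
The exponent equals $\frac n2+1+\frac{n-2}{4m+6}$.

It remains to integrate over $\alpha\in[0,1]^2$. The function $I_p$ is invariant under translation by $P_1(\ZZ_p)$, and \eqref{absbound} allows us to unfold the integral. The contribution of $K_j(\QQ)$ is
$$
X^{n-4}\sum_{\kappa\in K_j(\QQ)/P_1(\QQ)}\Phi_\infty(X^2\kappa)\sum_{\beta\in P_1(\QQ)/P_1(\ZZ)}\prod_pI_p(\kappa+\beta).
$$
The inner sum converges absolutely by Lemmas \ref{lem:resultant} and \ref{lem:gauss}, and it equals $\prod_p\Phi_p(\kappa)$. So the contribution is $T_j(X)$, and \eqref{absbound} gives the stated bound for it.

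Finally, if $m=\lfloor(n-14)/10\rfloor$ then $4m+6\geq(2n-16)/5$. Hence $(n-2)/(4m+6)\leq3$ for $n\geq38$.
\end{proof}

\section{The asymptotic formula}\label{sec:asymptotic}

In this section $m\geq1$ and $n\geq17m^2+24$.

\subsection{The terms of order $m$}
By Lemma \ref{lem:hankel}, each class in $K_m(\QQ)/P_1(\QQ)$ is uniquely of the form $r\kappa_\xi$ with $r\in\QQ_{>0}$ and $\xi\in\ZZ^{2m}$ primitive, where $D(\xi)\neq0$. The product formulas for $|D(\xi)|_v$ and $\gamma_v$ allow us to replace each $\Phi_v$ in \eqref{Tm} by $\Psi_v$. Put $g=g(r):=(X^2r)^{1/(2m+1)}$. By \eqref{homog},
$$
\Psi_\infty(X^2r,\xi)=g^{-mn/2}W(\xi/g)=(X^2r)^{-s}g^{-2m}W(\xi/g).
$$
Therefore
\begin{equation}\label{Triemann}
T_m(X)=X^{n-4-2s}\sum_{r\in\QQ_{>0}}r^{-s}g^{-2m}\sum_{\substack{\xi\text{ primitive}\\ D(\xi)\neq0}}W(\xi/g)\prod_p\Psi_p(r,\xi).
\end{equation}
Here $n-4-2s=\frac{m+1}{2m+1}(n-4)$. We write $r=r_1/r_2$ in lowest terms.

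\begin{prop}\label{prop:Tm}
One has $T_m(X)=(c_m+o(1))X^{n-4-2s}$. Moreover $c_{m,p}=1+O(p^{-1-\delta})$ with $\delta=1/(2m+1)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:majorant},
$$
r^{-s}\prod_p|\Psi_p(r,\xi)|\ll(r_1r_2)^{-1-\delta},\qquad g^{-2m}\sum_{\xi\neq0}|W(\xi/g)|\ll1,
$$
uniformly for primitive $\xi$ and $g>0$. By dominated convergence we may let $X\to\infty$ in \eqref{Triemann} for each $r$ separately.

Fix $r$. Extend $W$ and $\Psi_p(r,\cdot)$ by zero where $D(\xi)=0$, and replace $\Psi_p(r,\xi)$ by zero when $\xi\in p\ZZ_p^{2m}$. These functions are bounded, and they are continuous outside closed sets of measure zero. Let $h_p(r)$ be the integral of $\Psi_p(r,\cdot)$ over $\ZZ_p^{2m}$. Integral vectors are equidistributed in boxes and residue classes, so for each fixed $y$ we have
$$
\lim_{g\to\infty}g^{-2m}\sum_{\xi\in\ZZ^{2m}}W(\xi/g)\prod_{p\leq y}\Psi_p(r,\xi)=c_{m,\infty}\prod_{p\leq y}h_p(r).
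$$

To treat the primes $p>y$, we first show that the locus $b_\xi=0$ has codimension at least two. The greatest common divisor of the coefficients of $b_\xi$ is an $\SL_2$-invariant polynomial in $\xi$. It divides $\Delta(\xi)$, so it does not involve $\xi_{2m-1}$. The directions in which it is constant thus form a nonzero subrepresentation of an irreducible representation. Hence it is constant.

Ekedahl's sieve \cite{Ekedahl} concerns a closed subscheme of affine space over $\ZZ$ whose generic fibre has codimension at least two. It states that the set of integral points that reduce into the subscheme modulo some prime $p>y$ has upper density tending to zero as $y\to\infty$. Our products are bounded, so we may discard the $\xi$ with $b_\xi\equiv0\pmod p$ for some $p>y$, at a cost that tends to zero as $y\to\infty$. For the other $\xi$ with $D(\xi)\neq0$, Proposition \ref{prop:unram} gives $\prod_{p>y}\Psi_p(r,\xi)=1+O(1/y)$. The same proposition and the codimension bound give $h_p(r)=1+O(p^{-2})$ when $|r|_p=1$. We conclude that
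$$
\lim_{X\to\infty}\frac{T_m(X)}{X^{n-4-2s}}=c_{m,\infty}\sum_{r\in\QQ_{>0}}\prod_p|r|_p^sh_p(r).
$$

Let $u\in\ZZ_p^\times$. Then $h_p(u^{2m+1}r)=h_p(r)$ by \eqref{homog}, and $h_p(u^2r)=h_p(r)$ because $f_p(ux)=f_p(x)$. Hence $h_p(r)$ depends only on $|r|_p$, and the sum over $r$ equals
$$
\prod_p\sum_{k\in\ZZ}p^{-ks}h_p(p^k)=\prod_pc_{m,p}.
$$
By Proposition \ref{prop:majorant}, the terms with $k\neq0$ contribute $O(p^{-1-\delta})$ to $c_{m,p}$.
\end{proof}

\subsection{A power saving for $m=1$}

\begin{prop}\label{prop:T1}
For $n\geq41$ one has $T_1(X)=c_1X^{(2n-8)/3}+O(X^{(2n-10)/3+\varepsilon})$.
\end{prop}

\begin{proof}
Multiplying out the decompositions of Lemma \ref{lem:periodic} gives
$$
\prod_p\Psi_p(r,\xi)=\sum_{q\geq1,\ r_2\mid q}A_{r,q}(\xi),\qquad
A_{r,q}(\xi):=\prod_p\Psi_{p,\mathrm{ord}_p(q)}(r,\xi)\ll r^{1/2}q^{-(n-7)/2}.
$$
On primitive vectors, $A_{r,q}$ agrees with a function that has period $L=N_1r_1q^2$ and is supported on the $\xi$ with $\gcd(\xi,L)=1$.

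Let $A$ be any such function with $|A|\leq1$, and let $\overline A$ be its mean value. For every $h>0$, Lemma \ref{lem:lipschitz} gives
$$
\sum_{0\neq\xi\in\ZZ^2}A(\xi)W(\xi/h)=h^2\overline A\,c_{1,\infty}+O(\min(Lh,h^2)).
$$
Indeed, for $h\geq L$ we compare the sum over each residue class with an integral, and for $h<L$ both the sum and the main term are $O(h^2)$.

We detect primitivity by M\"obius inversion over $d$ prime to $L$, taking $h=g/d$. The function $A(d\xi)$ also has mean value $\overline A$. This yields
$$
\sum_{\substack{\xi\text{ primitive}\\ D(\xi)\neq0}}A(\xi)W(\xi/g)=g^2\overline A\,c_{1,\infty}\prod_{p\nmid L}(1-p^{-2})+O(Lg^{1+\varepsilon}).
$$
The at most $2n$ primitive zeros of $D$ contribute $O(\min(1,g^3))$, which is absorbed by the error.

Insert this in \eqref{Triemann}. The main terms add up to a constant multiple of $X^{(2n-8)/3}$. The errors add up to
$$
\ll X^{n-4}\sum_{r_1,r_2}(X^2r)^{\frac{1+\varepsilon}3-\frac n6}\,r^{1/2}r_1\sum_{r_2\mid q}q^{-(n-11)/2}
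\ll X^{\frac{2n-10}3+\varepsilon}\sum_{r_1,r_2}r_1^{2-\frac n6}r_2^{\frac{11}2-\frac n3}
$$
for small $\varepsilon$, and the last sum converges. The constant is $c_1$ by Proposition \ref{prop:Tm}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:higher}]
The hypothesis $n\geq17m^2+24$ implies that $n\geq10m+24$ and $n\geq(m+2)(4m+6)$. The first inequality lets us apply Theorem \ref{thm:explicit} with $m+1$ in place of $m$. By the second, the error there is no larger than the bound for $T_{m+1}$. Thus
$$
N(X)=\sum_{j=0}^mT_j(X)+O\left(X^{n(m+2)/(2m+3)}\right).
$$
We also have $n>4(m+1)(2m+3)$, which says that this exponent is less than $\frac{m+1}{2m+1}(n-4)$. Now apply Proposition \ref{prop:Tm}, and for $m=1$ apply Proposition \ref{prop:T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonzero}]
By Proposition \ref{prop:Tm}, only finitely many $c_{m,p}$ vanish, and the product of the others is nonzero. At each prime where $c_{m,p}=0$, take the lattice $\Lambda_p$ of Proposition \ref{prop:localnonzero}. Choose $A$ so that $A\ZZ_p^n=\Lambda_p$ at these primes and $A\ZZ_p^n=\ZZ_p^n$ at all others. The local constant of the new pair for the test function $f_v$ is a positive multiple of that of the old pair for $f_v\circ A^{-1}$. So $\prod_pc_{m,p}$ is a nonzero real number for the new pair. By Proposition \ref{prop:localnonzero}, $c_{m,\infty}$ takes both signs.

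It remains to check the sufficient condition. The coordinates in \eqref{diag} can be chosen so that, at real points, conjugate nonreal eigenvalues have conjugate coordinates. Select $m+1$ conjugate pairs, and give the remaining coordinates nonzero values coming from a real point. The equations $Q_{t^i}=0$ are then a Vandermonde system for the $2m+2$ selected values $x_j^2$. Its solution is compatible with conjugation. Taking square roots gives a nontrivial real zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeta}]
Take $f(x)=h(\|x\|)$ with $h\in C_c^\infty(\RR_{>0})$, and let $\widetilde h$ be the Mellin transform of $h$. Then $N(X)=0$ for small $X>0$, and for large $\mathrm{Re}(w)$,
$$
\int_0^\infty N(X)X^{-w-1}\,dX=2\widetilde h(w)\zeta(w)Z\left(\frac w{n-4}\right).
$$
We can choose $h$ so that $\widetilde h$ is nonzero at any given point. The continuation therefore follows from Theorem \ref{thm:main}. The pole at $\frac23$ is present if $c_1\neq0$ for such an $f$.

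Put $w_0=(2n-8)/3$. As a functional of $f$, the constant $c_1$ is an even distribution, and replacing $f(x)$ by $f(x/u)$ multiplies it by $u^{w_0}$. So on $C_c^\infty(\RR^n-0)$ it depends only on the even part of $\int_0^\infty f(ux)u^{w_0-1}du$. Every real, smooth, even function homogeneous of degree $-w_0$ is a difference of two functions of the form $\|x\|^{-w_0}$. Hence, if $c_1$ is not identically zero on $C_c^\infty(\RR^n-0)$, it is nonzero on $h(\|x\|)$ for some $h$ and some smooth metric.
\end{proof}

\section{Local bounds}\label{sec:bounds}

From now on we work at one place $v$ and usually omit it from absolute values and characters.

\begin{lem}\label{lem:resultant}
Let $n\geq2m+2$ and $\kappa=a/b\in K_m(\QQ_v)$, and put $\nu=\max(|a|,|b|)$. Then
$$
|\det b(M)|\,H_v(\kappa)\gg_v|\Res(a,b)|\,\nu^{n-2m-1}.
$$
\end{lem}

\begin{proof}
The left side is $\prod_j\phi_j$, where $\phi_j=\max(|a(\lambda_j)|,|b(\lambda_j)|)$. Order the eigenvalues so that $\phi_1\leq\dots\leq\phi_n$. Lagrange interpolation at $\lambda_1,\dots,\lambda_{m+2}$ shows that $\phi_j\gg_v\nu$ for $j\geq m+2$, and in particular for $j\geq2m+2$.

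Compose the Sylvester map with evaluation at $\lambda_1,\dots,\lambda_{2m+1}$. The determinant is $\Res(a,b)$ times a nonzero Vandermonde determinant, and the entries of the $j$th row are $\ll_v\phi_j$. Hence $|\Res(a,b)|\ll_v\phi_1\cdots\phi_{2m+1}$. In both steps the constant is $1$ at every prime where the $\lambda_j$ are integral and their differences are units.
\end{proof}

\begin{lem}\label{lem:gauss}
Let $\kappa\in\QQ_v(t)$ have no pole at any $\lambda_j$, and let $y\in\QQ_v^n$. If $v=p$ then $I_p(\kappa,y)\ll_pH_p(\kappa)^{-1/2}$. If $v=\infty$ then
$$
I_\infty(\kappa,y)\ll H_\infty(\kappa)^{-1/2}\left(1+|(1+J_\kappa^2)^{-1/2}y|\right)^{-n-1},
$$
uniformly for $f$ in a bounded subset of $\mathcal{S}(\RR^n)$. At a fixed prime the bound holds for any Schwartz function $f_p$, with a constant depending on $f_p$.
\end{lem}

\begin{proof}
Let $H'$ be the largest absolute value of a minor of $J_\kappa$, the empty minor being $1$. We obtain $J_\kappa$ from $\mathrm{diag}(\kappa(\lambda_j))$ by multiplying on each side by a fixed invertible matrix over $\overline\QQ$. By the Cauchy--Binet formula $H'\asymp H_v(\kappa)$, with equality at almost all primes.

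Let $v=p$. Then
$$
|I_p(\kappa,y)|^2\leq\int\left|\int f_p(x+z)\overline{f_p(x)}\psi(x^tJ_\kappa z)\,dx\right|dz.
$$
For the standard $f_p$, the inner integral vanishes unless both $z$ and $J_\kappa z$ lie in $\ZZ_p^n$. By the theory of elementary divisors, these $z$ have measure $1/H'$. For a general $f_p$ we replace $\ZZ_p^n$ by a larger lattice.

Let $v=\infty$. After an orthogonal substitution $J_\kappa=\mathrm{diag}(\mu_i)$, and $H'\asymp\prod_i\max(1,|\mu_i|)$. Absorb into $f$ the factors $\psi(\mu_ix_i^2/2)$ with $|\mu_i|\leq1$. Write $y=(y',y'')$, where $y'$ collects the coordinates with $|\mu_i|>1$, and apply \eqref{weil} in those variables. Then $|I_\infty(\kappa,y)|$ equals
$$
\prod_{|\mu_i|>1}|\mu_i|^{-1/2}\cdot\left|\int\widehat f(z',y'')\,\psi\Big(-\sum\frac{z_i^2}{2\mu_i}\Big)\psi\Big(\sum\frac{z_iy_i}{\mu_i}\Big)dz'\right|,
$$
where the sums run over the $i$ with $|\mu_i|>1$. The product of the first two factors of the integrand stays in a bounded subset of the Schwartz space. So the integral decays rapidly in $y''$ and the $y_i/\mu_i$, uniformly in the $\mu_i$.
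\end{proof}

By Lemma \ref{lem:gauss} we have $\Psi_v\ll_v\Psi_v^*$, where
$$
\Psi_v^*(r,\xi):=|D(\xi)|^{-1/2}\int_{P_1(\QQ_v)}H_v(r\kappa_\xi+\beta)^{-1/2}\,d\beta.
$$

\begin{prop}\label{prop:majorant}
Let $m\geq1$ and $n\geq17m^2+24$. The function $\Psi_v$ is continuous where $D(\xi)\neq0$. With $\rho=|r|^{1/(2m+1)}$ one has
$$
|r|^s\Psi_v^*(r,\xi)\ll_v\rho^{-2m}\max\left(\frac{|\xi|}\rho,\frac\rho{|\xi|}\right)^{-4m-2}.
$$
In particular $W(\xi)\ll(1+|\xi|)^{-4m-2}$, and for $|\xi|_p=1$,
$$
|r|_p^s\Psi_p(r,\xi)\ll_p\max(|r|_p,|r|_p^{-1})^{-1-1/(2m+1)}.
$$
\end{prop}

\begin{proof}
Put $b=b_\xi$, $a=ra_\xi+\beta b$, $\nu=\max(|a|,|b|)$ and $\sigma=(n-2m-5)/2$. Then $\Res(a,b)=\pm r^m$, and Lemma \ref{lem:resultant} gives
\begin{equation}\label{integrand}
|D(\xi)|^{-1/2}H_v(a/b)^{-1/2}\ll_v|r|^{-m/2}\nu^{-\sigma-2}.
\end{equation}
Continuity follows by dominated convergence. The set of $\beta$ with $\nu\leq U$ has diameter $\ll_vU/|b|$. Write the minimum of $\nu$ over $\beta$ as $\eta\rho^m$. Summing over $U$ in a geometric progression, we get
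$$
|r|^s\Psi_v^*(r,\xi)\ll_v|r|^{s-m/2}|b|^{-2}(\eta\rho^m)^{-\sigma}=|b|^{-2}\eta^{-\sigma}.
$$
Here we used $(2m+1)(s-m/2)=m\sigma$. At a prime $p$ the geometric series costs a factor $(1-p^{-\sigma})^{-1}$, which the notation $\ll_v$ allows.

Take $\beta$ at which the minimum is attained. From $|r|^m\ll_v|a|^m|b|^{m+1}$ we obtain
$$
\eta\gg_v1,\qquad|b|\gg_v\rho^m/\eta.
$$
Since $|b|\ll_v|\xi|^m$, it follows that $\eta\gg_v(\rho/|\xi|)^m$. By \eqref{resdef}, the coordinates of $\Res(a,b)\res(a,b)=\pm r^{m-1}\xi$ are integral forms of degree $2m-1$ in $(a,b)$. Hence $|r|^{m-1}|\xi|\ll_v(\eta\rho^m)^{2m-1}$, that is, $|\xi|\ll_v\eta^{2m-1}\rho$. Altogether
$$
|r|^s\Psi_v^*(r,\xi)\ll_v\rho^{-2m}\eta^{2-\sigma}\ll_v\rho^{-2m}\max\left(\frac{|\xi|}\rho,\frac\rho{|\xi|}\right)^{-\frac{\sigma-2}{2m-1}}.
$$
Finally $(\sigma-2)/(2m-1)\geq4m+2$, because $n\geq16m^2+2m+5$.
\end{proof}

\section{Regularity in order one}\label{sec:regularity}

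Let $m=1$ and $n\geq41$. We identify $\xi$ with the linear polynomial $\ell=b_\xi=\xi_0t-\xi_1$. Then $G_\xi=Q_\ell$ and $D(\xi)=\det J_\ell$. By Lemma \ref{lem:hankel}(3), $\kappa_\xi$ is the class of $\ell'^2/\ell$ for any $\ell'\in P_1$ with $\det(\ell,\ell')=1$.

Suppose that $J_{\ell'}$ is invertible, and put $f_\beta=f_v\psi(Q_\beta)$. Apply \eqref{weil} with $G=-Q_\ell/r$ and $h(y)=\widehat{f_\beta}(J_{\ell'}y)$. Since $J_{\ell'}J_\ell^{-1}J_{\ell'}=J_{\ell'^2/\ell}$, we obtain
\begin{equation}\label{F}
\begin{split}
F(\ell,\ell',\beta)&:=\gamma_v(-Q_\ell/r)|\det J_\ell|^{-1/2}I_v\left(\beta+r\ell'^2/\ell\right)\\
&\phantom{:}=|r|^{-n/2}|\det J_{\ell'}|^{-1}\int\widehat{f_\beta}(z)\,\psi\left(-Q_\ell(J_{\ell'}^{-1}z)/r\right)dz.
\end{split}
\end{equation}
The second expression also makes sense when $\det J_\ell=0$. We have $\Psi_v(r,\ell)=\int F\,d\beta$. By Lemma \ref{lem:gauss} and \eqref{integrand},
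\begin{equation}\label{Fbound}
F\ll_v|r|^{-1/2}\nu^{-(n-3)/2},\qquad\nu=\max(|\ell|,|\beta\ell+r\ell'^2|).
\end{equation}

\subsection{Archimedean case}

\begin{lem}\label{lem:lipschitz}
The function $W$ extends to a Lipschitz function on $\RR^2$ that is $C^1$ away from the origin. One has $|W(\ell)|+|\nabla W(\ell)|\ll(1+|\ell|)^{-3}$.
\end{lem}

\begin{proof}
Here $r=1$. Fix $\ell_0\neq0$. Choose $\ell_0'$ with $\det(\ell_0,\ell_0')=1$, in a direction bounded away from that of $\ell_0$ and from the finitely many directions in which the pencil is singular. Then $|\ell_0'|\asymp|\ell_0|^{-1}$ and $|J_{\ell_0'}^{-1}|\ll|\ell_0|$. For $\ell$ near $\ell_0$ take $\ell'=\ell_0'/\det(\ell,\ell_0')$. With this choice
$$
\nu\asymp|\ell|+|\ell|^{-2}+|\beta||\ell|.
$$

Differentiate the second expression in \eqref{F} with respect to $\ell$. The prefactor contributes $O(|F|/|\ell|)$. The phase multiplies $\widehat{f_\beta}$ by a quadratic form with coefficients $O(|\ell|^2)$. This amounts to applying a second order differential operator to $f_\beta$. It therefore replaces $f$ by $|\ell|^2(1+|\beta|)^2$ times an element of a bounded subset of $\mathcal{S}(\RR^n)$. By \eqref{Fbound},
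$$
\nabla_\ell F\ll\left(|\ell|^{-1}+|\ell|^2(1+|\beta|)^2\right)\nu^{-(n-3)/2}\ll\nu^{-(n-7)/2}.
$$
By continuity these bounds persist where $\det J_\ell=0$. Integrating over $\beta$ gives
\[
|W(\ell)|+|\nabla W(\ell)|\ll|\ell|^{-2}(|\ell|+|\ell|^{-2})^{-(n-11)/2}.\qedhere
\]
\end{proof}

\subsection{Nonarchimedean case}
Let $v=p$ and $|\ell|=1$, and take $\ell'$ integral. Then $\ell,\ell'$ is a basis of $P_1(\ZZ_p)$, so $\nu=\max(1,|r|,|\beta|)$. Let $\Psi_{p,k}(r,\ell)$ be the integral of $F$ over the $\beta$ with $\nu=p^k$. It does not depend on $\ell'$, because both $F$ and $\nu$ are determined by $r$, $\ell$ and the numerator $\beta\ell+r\ell'^2$. We have $\Psi_p=\sum_{k\geq0}\Psi_{p,k}$, and $\Psi_{p,k}=0$ unless $p^k\geq|r|$.

\begin{lem}\label{lem:periodic}
There is an integer $N_1\geq1$, independent of $p$, with the following properties.
\begin{enumerate}
\item One has $\Psi_{p,k}(r,\ell)\ll_p|r|^{-1/2}p^{-k(n-7)/2}$.
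\item If $|\ell-\tilde\ell|<1$ and $|\ell-\tilde\ell|\leq|N_1r|p^{-2k}$ then $\Psi_{p,k}(r,\ell)=\Psi_{p,k}(r,\tilde\ell)$.
\item If $p\nmid N_1$ and $|r|=1$ then $\Psi_{p,0}(r,\ell)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{Fbound}. The polynomial $i\mapsto\det J_{\ell'+i\ell}$ has the same content as the binary form $\det J_\alpha$. By interpolation at $i=0,\dots,n$, we can therefore choose $\ell'$ with $|J_{\ell'}^{-1}|\leq C_p$. Here $C_p$ is independent of $\ell$ and equals $1$ for almost all $p$. Choose $N_1$ with $|N_1|_p\leq C_p^{-2}$ for all $p$.

If $|\beta|\leq p^k$ then $f_\beta$ is invariant under translation by $p^k\ZZ_p^n$, so $\widehat{f_\beta}$ is supported in $|z|\leq p^k$. Replace $(\ell,\ell')$ by $(\tilde\ell,\ell'/\det(\tilde\ell,\ell'))$ in the second line of \eqref{F}. The prefactor is unchanged, and the argument of $\psi$ changes by at most $|\ell-\tilde\ell|C_p^2p^{2k}/|r|\leq1$. This proves (2).

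In the situation of (3), $\widehat{f_\beta}$ is the characteristic function of $\ZZ_p^n$, and the character in \eqref{F} is trivial on its support. So $F=1$.
\end{proof}

\section{Nonvanishing of the local constants}\label{sec:nonzero}

In this section $f_v$ is an arbitrary Schwartz function on $\QQ_v^n$, and $c(f_v)$ denotes the integral $c_{m,v}$ of \eqref{cm}. It converges absolutely by Proposition \ref{prop:majorant}.

\begin{prop}\label{prop:localnonzero}
Let $m\geq1$ and $n\geq17m^2+24$. For each prime $p$ there is a lattice $\Lambda_p\subseteq\ZZ_p^n$ on whose characteristic function $c$ is nonzero. If the forms $Q_{t^i}$, $0\leq i\leq2m+1$, have a nontrivial common real zero, then $c$ takes both signs on the nonnegative functions in $C_c^\infty(\RR^n-0)$.
\end{prop}

\begin{proof}
We write $c$ as an integral over $K_m(\QQ_v)$, and then choose a test function that concentrates this integral near one point.

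\emph{The measure.} Let $R=\QQ_v[M]$, an algebra of dimension $n$. The map $\kappa\mapsto\kappa(M)$ embeds $K_m(\QQ_v)$ in $R$ as a submanifold of dimension $2m+2$, with tangent space $b^{-2}P_{2m+1}$ at $a/b$. Indeed, the tangent vectors are $(\dot ab-a\dot b)/b^2$, and $P_{2m+1}$ injects into $R$. Moreover, suppose that $a_i/b_i\to a/b$ in $R$, with $\max(|a_i|,|b_i|)=1$. For any limit point $(a',b')$ of $(a_i,b_i)$, the polynomial $a'b-ab'$ vanishes at every $\lambda_j$, hence identically. So $(a',b')$ is proportional to $(a,b)$.

The map $(r,\xi)\mapsto r\kappa_\xi$ of Lemma \ref{lem:hankel} is regular, and $\res$ gives a regular inverse modulo the action of $u$. At a prime, the weight $|r|^s\gamma_p(-G_\xi/r)|D(\xi)|^{-1/2}$ is invariant under the action of $u\in\ZZ_p^\times$. At the real place, each orbit contains exactly one pair with $r=1$. Hence
$$
c(f_v)=\int_{K_m(\QQ_v)}I_v(\kappa)\,d\mu(\kappa),
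$$
where $\mu$ is independent of $f_v$ and has a continuous, nowhere vanishing complex density. By \eqref{cm}, dilation by $u^2$ multiplies $\mu$ by $|u|^{2s+4}$. By Proposition \ref{prop:majorant}, $H_v^{-1/2}$ is integrable against $|\mu|$. So is $(1+|\kappa(M)|)^{-n/2}$.

\emph{A base point.} Let $\Omega$ be the set of $x\in\QQ_v^n$ all of whose coordinates in \eqref{diag} are nonzero. We claim that the $2m+2$ forms $Q_{t^i}$ have a common zero $x_1\in\Omega$. They have a nontrivial common zero. At the real place this is our hypothesis. At a prime it follows from Martin's theorem \cite{Martin}: for even $k$, any $k$ quadratic forms over $\QQ_p$ in more than $2k^2$ variables have a nontrivial common zero. This applies since $n>8(m+1)^2$.

By the Vandermonde determinant, at least $2m+3$ coordinates of a nontrivial zero are nonzero, and the Jacobian has full rank in any $2m+2$ of them. So the zero is a smooth point of the zero locus, and the vanishing coordinates belong to a system of local coordinates there. The nearby $\QQ_v$-points are Zariski dense in the component through this point, which proves the claim.

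Fix any $\kappa_0=a_0/b_0\in K_m(\QQ_v)$, with tangent space $T$, and put $x_0=b_0(M)x_1\in\Omega$. Then $Q_\kappa(x_0)=0$ for all $\kappa\in T$.

\emph{The test functions.} Define $\pi:\QQ_v^n\to R^*$ by $\pi(x)(\kappa)=Q_\kappa(x)$. By \eqref{diag} it is a local isomorphism on $\Omega$. Take $f_0\in C_c^\infty(\Omega)$ with $f_0\geq0$ and $f_0(x_0)>0$. The image of $f_0\,dx$ under $\pi$ has a density $\phi\in C_c^\infty(R^*)$. This density is nonnegative, and it is positive at $\pi(x_0)\in T^\perp$. By Fourier inversion,
$$
\int_T\widehat\phi=\int_{T^\perp}\phi>0
$$
for suitable Haar measures.

For $u\in\QQ_v^\times$ put $f^{(u)}=f_0\,\psi(-u^2Q_{\kappa_0})$. Then
$$
c(f^{(u)})=\int\widehat\phi(\kappa-u^2\kappa_0)\,d\mu(\kappa)=|u|^{2s+4}\int\widehat\phi\left(u^2(\kappa-\kappa_0)\right)d\mu(\kappa).
$$
Let $|u|\to\infty$. Since $\widehat\phi$ is a Schwartz function, the part of the last integral outside any neighbourhood of $\kappa_0$ decays faster than every power of $|u|$. In a chart at $\kappa_0$, we rescale by $u^2$ and use dominated convergence. This gives
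$$
c(f^{(u)})\sim C|u|^{2s-4m},
$$
where $C\neq0$ is $\int_T\widehat\phi$ times the density of $\mu$ at $\kappa_0$.

\emph{Conclusion.} At the real place, $2s>4m$ because $n>8m+8$. So $c$ is unbounded on the real or the imaginary parts of the $f^{(u)}$. These functions are bounded in absolute value by $f_0$. Hence $c$ takes both signs on the nonnegative functions $f_0\pm\mathrm{Re}\,f^{(u)}$ and $f_0\pm\mathrm{Im}\,f^{(u)}$.

At a prime, $c$ is nonzero and invariant under dilation by $\ZZ_p^\times$. By averaging, it is nonzero on some $\ZZ_p^\times$-invariant Schwartz function. Such functions are spanned by characteristic functions of lattices, since the $\ZZ_p^\times$-orbit of an element $x$ of a finite $\ZZ_p$-module is $\ZZ_px\setminus p\ZZ_px$ when $x\neq0$. So $c$ is nonzero on the characteristic function of some lattice. Dilation by $p$ multiplies $c$ by a nonzero constant, so we can take the lattice inside $\ZZ_p^n$.
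\end{proof}

\section{The unramified computation}\label{sec:unram}

We return to the standard test function $f_p$. The point of the next proposition is that it holds however highly $p$ divides $D(\xi)$. Thus the normalization of $\Psi_p$ removes both the size and the argument of the Gauss sum.

\begin{prop}\label{prop:unram}
Let $m\geq1$ and $n\geq17m^2+24$, and let $p$ be sufficiently large in terms of $Q,Q'$ and $m$. Suppose that $r\in\ZZ_p^\times$ and $\xi\in\ZZ_p^{2m}$, with $D(\xi)\neq0$ and $b_\xi\not\equiv0\pmod p$. Then $\Psi_p(r,\xi)=1+O(p^{-2})$, uniformly in $r$ and $\xi$.
\end{prop}

\begin{proof}
The binary forms $\det J_\alpha$ and $b_\xi$ are nonzero modulo $p$, and together they have at most $n+m$ zeros in $\mathbb{P}^1(\mathbb{F}_p)$. After changing the basis of the pencil by an element of $\SL_2(\ZZ)$, we may assume that $\det J$ and $\Delta=\Delta(\xi)$ are units. The pairings $\tau(xy)$ and $\xi(xy)$ on $\mathcal{O}=\ZZ_p[t]/(b_\xi)$ are then perfect. Hence $a_\xi(\theta)\in\mathcal{O}^\times$. We take $a_\xi\in\ZZ_p[t]$ of degree less than $m$ and write $\kappa=a_\xi/b_\xi$.

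Let $C$ be the matrix of $G_\xi$. It is obtained from $B_\xi(M)$ by multiplying each block on the left by $J$. Apply \eqref{weil} to $-G_\xi/r$ and the characteristic function of $\ZZ_p^{mn}$. This gives
\begin{equation}\label{milgram}
1=\gamma_p(-G_\xi/r)|D(\xi)|^{-1/2}\int_{\ZZ_p^{mn}}\psi(rG_\xi^\vee(z))\,dz.
\end{equation}
The integrand depends only on the class of $z$ in the finite group $\ZZ_p^{mn}/C\ZZ_p^{mn}$.

By \eqref{gram}, the cokernel of $B_\xi(t)$ on $\ZZ_p[t]^m$ is $\mathrm{Hom}(\mathcal{O},\ZZ_p)$, with $t$ acting through $\theta$. This module is generated by $\tau$, hence by the last basis vector. Tensor over $\ZZ_p[t]$ with $\ZZ_p^n$, on which $t$ acts through $M$. We find that the homomorphism
$$
\ZZ_p^n\longrightarrow\ZZ_p^{mn}/C\ZZ_p^{mn},\qquad x\longmapsto z(x):=(0,\dots,0,\Delta^{-1}Jx),
$$
is surjective. By Lemma \ref{lem:hankel}(3), $G_\xi^\vee(z(x))=Q_\kappa(x)$. The integral in \eqref{milgram} therefore equals $I_p(r\kappa)$. It follows that the $\beta\in P_1(\ZZ_p)$ contribute exactly $1$ to $\Psi_p(r,\xi)$.

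If $|\beta|=p^k>1$ then $\max(|ra_\xi+\beta b_\xi|,|b_\xi|)=p^k$. This quantity is unaffected by the change of basis. By Lemma \ref{lem:gauss} and \eqref{integrand}, the remaining $\beta$ contribute
\[
\ll\sum_{k\geq1}p^{2k-k(n-2m-1)/2}\ll p^{-2}.\qedhere
\]
\end{proof}

\end{document}
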